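\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\lt}{\otimes^{\mathbf L}}
\newcommand{\bl}{{\bullet}}

\begin{document}
\title{Quantum supergroups and odd link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
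Using quiver Hecke superalgebras, we construct an integral homology theory for links colored by arbitrary dominant weights of quantum $\osp(1|2n)$. For the $2$-dimensional module of quantum $\osp(1|2)$ we prove that it is odd Khovanov homology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Khovanov homology \cite{Kh} has an odd counterpart, discovered by Ozsv\'ath, Rasmussen and Szab\'o \cite{ORS}. The two theories agree modulo $2$ and differ over $\Q$. The even one is explained by higher representation theory: starting from the KLR algebras \cite{KL,Ro}, Webster \cite{We} built link homologies for all simple Lie algebras and all colors, with Khovanov homology as the first case.

The odd theory has long been expected to come from quantum $\osp(1|2)$. This expectation motivated the odd nilHecke algebra \cite{EKL}, and the categorification of quantum covering groups \cite{HW,EL} by the quiver Hecke superalgebras of \cite{KKT}. Clark, Hill and Wang \cite{CHW} obtained canonical bases for these covering groups and for their modules $V(\la)$. Their setting admits every dominant weight, including the weights of spin type, which have no classical counterpart. Clark \cite{Cl} constructed the resulting link polynomials for $\osp(1|2n)$, the only family of finite type, and showed that they are those of $\so(2n+1)$ up to a substitution and a normalization. On physical grounds, Mikhaylov and Witten \cite{MW} proposed that $\osp(1|2n)$ should give an odd companion of $\so(2n+1)$ link homology. To our knowledge no such homology has been constructed, and odd Khovanov homology has not been derived from quiver Hecke superalgebras. Other approaches in rank one use odd arc algebras \cite{NP} or graded $\mathfrak{gl}_2$-foams \cite{SV}.

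In this paper we do both. For every $n$ and every link colored by dominant weights, we define a complex of graded abelian groups and prove that its quasi-isomorphism type is a link invariant (Theorem~\ref{th:inv}). It depends on a sign $\pi$, with $\pi=-1$ for $\osp(1|2n)$ and $\pi=1$ for $\so(2n+1)$, and the two versions coincide modulo $2$. For spin and vector colors, and for all colors when $n=1$, its Euler characteristic converges to the Reshetikhin--Turaev invariant (Theorem~\ref{th:euler}). For $n=1$, $\pi=-1$ and the $2$-dimensional color, its cohomology is odd Khovanov homology over $\Z$ (Theorem~\ref{th:odd}).

The ingredients are super versions of Webster's: algebras of diagrams with red and black strands, bimodules with red crossings, and a simple module for a cup. (Related superalgebras appear in \cite{Mo}.) Our proof of invariance differs from his. He works with a categorical action of the whole quantum group and proves isomorphisms of functors, which in the super setting would involve many signs. We present links as plats and use Birman's theorem \cite{Bi}, as Bigelow \cite{Big} did for the Jones polynomial. Every move then says that some complex is a particular \emph{simple module}. Such a module is recognized by its character, so the signs never have to be computed. From the theory of quiver Hecke superalgebras we need only basic facts on simple modules and the cyclotomic categorification theorem \cite{KK,KKO}.

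The sections are arranged as follows. Section~\ref{sec:alg} introduces the algebras and the crossing bimodules. In Section~\ref{sec:cups} we construct the cups and formulate the main theorems. Invariance is proved in Section~\ref{sec:inv}, and the Euler characteristic is computed in Section~\ref{sec:decat}. In Section~\ref{sec:rank1} we treat odd rank one. There the exterior algebras of \cite{ORS} arise from deforming the red strands by an odd parameter, and the same deformation determines the edge signs.

Modules are always supermodules with an internal $\frac12\Z$-grading. Isomorphisms preserve degrees and may be even or odd. Complexes are bounded above and are regarded in the derived category. The shift $\{h,j\}$ raises cohomological degree by $h$ and internal degree by $j$.

\section{Quiver Hecke superalgebras with red strands}\label{sec:alg}

\subsection{Diagrams}

Let $I=\{0,\dots,n-1\}$ index the simple roots of type $B_n$, with $(\alpha_0,\alpha_0)=2$, $(\alpha_i,\alpha_i)=4$ for $i>0$, and $(\alpha_i,\alpha_{i+1})=-2$. For a dominant weight $\la\in P^+$ put $\la_i=\langle\alpha_i^\vee,\la\rangle$. Let $V(\la)$ be the simple $U_q(\so(2n+1))$-module of highest weight $\la$. Its lowest weight is $-\la$. Fix $\pi=\pm1$, and set $\pi_0=\pi$ and $\pi_i=1$ for $i>0$.

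A \emph{word} is a sequence of \emph{black} letters $i\in I$ and \emph{red} letters $\la\in P^+$. These have weights $\wt i=-\alpha_i$ and $\wt\la=\la$. Let $P_\la=\Z$ and $P_i=\Z[x]$, where $x$ is odd exactly when $\pi_i=-1$. For a word $u$, let $P_u$ be the super tensor product over its letters. We write $z=x^2$ for the letter $0$, and $z=x$ for the other black letters.

A \emph{dot} is multiplication by $x$. A \emph{crossing} is the following map $P_a\otimes P_b\to P_b\otimes P_a$. If $a=b=i$ is black, it is the divided difference operator $\partial$ determined by
\[
\partial(1)=0,\qquad \partial x_2-\pi_ix_1\partial=1=x_2\partial-\pi_i\partial x_1 .
\]
Otherwise it is the flip, multiplied by $z_a-z_b$ if $(a,b)=(i+1,i)$, and by $x^{\la_i}$ if $(a,b)=(i,\la)$. A \emph{diagram} is a composite of dots and crossings, read upwards. The following relations hold.
\begin{enumerate}
\item[(D1)] Dots and crossings on disjoint strands supercommute.
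\item[(D2)] A dot passes through a crossing up to sign. There is an error term $\pm1$ if both strands have the same black label.
\item[(D3)] A double crossing is $0$ for labels $i,i$, is $\pm(z_i-z_j)$ for adjacent $i,j$, is $1$ for distant $i,j$, and is $x^{\la_i}$ for $i,\la$.
\item[(D4)] The braid relation on three strands holds up to sign. There is an error term, polynomial in the dots, if the outer strands have the same black label.
\end{enumerate}
On black strands this is the polynomial representation of the quiver Hecke superalgebra $R$ of \cite{KKT,HW}, which is the KLR algebra when $\pi=1$. With red strands present, the only further facts needed are that $\partial x_1^m-\pi_i^mx_2^m\partial$ is a polynomial, and that $\partial$ commutes with $x_1^mx_2^m$ up to sign.

For a permutation $w$, let $B_w\subset\bigoplus_{u,v}\Hom(P_u,P_v)$ be spanned by the diagrams whose red strands realize $w$, with no two of them crossing twice. The diagrams without red crossings span an algebra $A$ with idempotents $e(u)$, and each $B_w$ is an $A$-bimodule. We write $B_k$ for $B_{s_k}$. Modulo $2$ nothing depends on $\pi$.

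Give a dot on an $i$-strand degree $(\alpha_i,\alpha_i)$, and give a crossing degree $-(\wt a,\wt b)$. For fixed $u,v,w$, the degree of a diagram differs by a constant from its degree as an operator. In particular the degree determines the parity. Hence simple modules stay simple when parity is forgotten. Over an algebraically closed field, the simple modules of a tensor product are therefore outer products $\boxtimes$.

\subsection{Bases and induction}

For a permutation $\sigma$ of all the strands, choose a reduced expression and let $\tau_\sigma$ be its diagram.

\begin{lem}\label{lem:basis}
The group $e(v)B_we(u)$ has a $\Z$-basis $\tau_\sigma x^{\mathbf a}$. Here $x^{\mathbf a}$ is a monomial in the dots, and $\sigma$ carries $u$ to $v$ and induces $w$ on the red letters. The expansion of a diagram involves only permutations which are products of subsequences of its crossings. Changing the reduced expression changes $\tau_\sigma$ by a sign and by terms with shorter permutations.
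\end{lem}

\begin{proof}
Use (D1)--(D4) to move the dots down, to pass between reduced expressions, and to remove double crossings. Error terms have fewer crossings and the same red crossings. Induction proves everything except linear independence, which can be checked modulo $2$. There $\tau_\sigma$ acts as a nonzero rational function times the permutation of the black variables, plus terms with shorter black permutations. Finally, $\sigma$ is determined by $u,v,w$ and its black permutation.
\end{proof}

The \emph{type} of a word is its red subsequence together with its total weight. Our modules are supported on one type. The summand of $A$ of a given type is finite over the central ring of symmetric polynomials in the $z$'s. Thus all complexes below have finitely generated cohomology in each bidegree. The \emph{words} of a module $Y$ are the $u$ with $e(u)Y\neq0$, and $\ch Y=\sum_u\dim_q e(u)Y\cdot u$.

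A \emph{splitting} is a sequence of types, called its blocks. It defines the idempotent $e$ of all concatenations of words of these types, and a subalgebra $A'=A_1\otimes\dots\otimes A_r$ of $eAe$. Restriction is $Y\mapsto eY$, and $\Ind Z=Ae\otimes_{A'}Z$. Put $Y\circ Y'=\Ind(Y\boxtimes Y')$. We view $P_i$ and $P_\la$ as modules on one letter, and abbreviate $P_\la$ to $\la$. We write $B_wY$ for $B_w\lt_AY$. A \emph{shuffle} is a permutation which preserves the order within each block.

\begin{lem}\label{lem:ind}
Fix a splitting. Let $w$ be a shuffle of the red letters, and let $w'=w_1\times\dots\times w_r$ permute the red letters within the blocks.
\begin{enumerate}
\item $B_we$ is projective over $A'$, and $B_w\Ind Z=\bigoplus_{u,\sigma}\tau_\sigma e(u)Z$ lies in cohomological degree $0$. Here $\sigma$ runs over the shuffles of $u$ which induce $w$.
\item Induction and restriction intertwine $B_{w'}$ and $B'=B_{w_1}\otimes\dots\otimes B_{w_r}$.
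\item For any permutations $y,y'$ whose lengths add, multiplication is an isomorphism $B_y\lt B_{y'}\cong B_{yy'}$.
\end{enumerate}
\end{lem}

\begin{proof}
A permutation is uniquely a shuffle times a block permutation, the lengths add, and this factorization is compatible with passing to the red letters. So Lemma~\ref{lem:basis} gives $B_{ww'}e=\bigoplus\tau_\sigma e(u)B'=B_we\otimes_{A'}B'$. Taking $w'=1$ gives (1). Taking $w=1$ gives (2) for induction, and the same argument upside down gives (2) for restriction.

For (3) we may assume $y'=s_k$. Every word belongs to a splitting in which the red letters $k,k+1$ share a block and each other red letter has its own. Then $y$ is a shuffle, and $B_y\lt B_ke=B_ye\otimes_{A'}B'=B_{ys_k}e$.
\end{proof}

By (3), each positive braid $\beta$ has a well-defined complex of bimodules $B_\beta$. The relations (D1)--(D4) are symmetric under both reflections of the plane. We shall therefore use our lemmas also for right modules, and with words read backwards.

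\subsection{Closed modules}

For the rest of this section we extend scalars to an algebraically closed field $\kk$. A module is \emph{left closed} if all its words begin with a red letter. It is \emph{closed} if they also end with one. The same terms apply to complexes through their cohomology. By Lemma~\ref{lem:ind}(2), applied to a block with one black letter, each $B_w$ preserves both properties.

Let $T$ be the quotient of $A$ by the idempotents of all words beginning with a black letter. For a single red letter $\la$ it is the cyclotomic quotient $R^\la=R/(x_1^{\la_{u_1}}e(u))$. Indeed, by Lemma~\ref{lem:basis}, a diagram passing through a killed idempotent is a combination of diagrams which pull some initial strands across the red one and back, and (D3) applies.

We use the following known results. They hold in every characteristic, since in characteristic $2$ the algebra $R$ is the KLR algebra.
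\begin{enumerate}
\item[(K1)] \cite{KL,EKL,HW,KKO} The characters of the simple $R$-modules, taken up to shift, are linearly independent. Let $M$ be simple, and let $\varepsilon$ be the largest number of final letters $i$ in its words. Then $M$ is a quotient of $M'\circ L(i^\varepsilon)$, where no word of $M'$ ends in $i$, and the $\varepsilon$th power of the last dot kills the simple nilHecke module $L(i^\varepsilon)$.
\item[(K2)] \cite{KK,KKO} Each summand $R^\la(\nu)$ of black weight $-\nu$ is finite dimensional. With parity forgotten, the Grothendieck groups of projective and of finite-dimensional $R^\la$-modules are integral forms of $V(\la)$. Deleting a last letter $i$ gives $E_i$, and induction gives $F_i$ up to a power of $q$. The graded dimensions of Hom spaces between projectives are given by the contravariant form.
\end{enumerate}

\begin{lem}\label{lem:char}
Let $S$ be a simple module whose words all have their red letters in the same positions. Any module with the character of $S$ is isomorphic to $S$.
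\end{lem}

\begin{proof}
Crossings of red with black strands act by zero on both modules. So they are modules over a tensor product of copies of $R$, and (K1) applies.
\end{proof}

\begin{lem}\label{lem:gen}
The bounded derived category of finite-dimensional modules with $\ell\ge1$ red letters is generated by the products $Y_1\circ\dots\circ Y_\ell$ of simple modules with one red letter each, where $Y_2,\dots,Y_\ell$ are left closed. For left closed complexes one needs only the products with $Y_1$ left closed, and these have linearly independent characters.
\end{lem}

\begin{proof}
Let $Y$ be simple and $\ell\geq2$. Choose a word of $Y$ whose last red letter is as far right as possible, and split it just before that letter. The restriction of $Y$ has a simple submodule $M\boxtimes N$, and $N$ is left closed by maximality. So $M\circ N$ surjects onto $Y$.

Every nontrivial shuffle in $M\circ N$ moves the last red letter to the left. Hence that letter is further left in all words of the kernel. Induction on its position and on $\ell$ proves generation. The same triangularity, together with (K1), proves independence.
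\end{proof}

The next lemma is a form of the exact sequence of Kang and Kashiwara \cite{KK}. We denote by $\sigma_0$ the shuffle which exchanges two blocks.

\begin{lem}\label{lem:KK}
Let $Y$ be finite dimensional and left closed. Let $Y'=\tau_{\sigma_0}(Y\boxtimes P_i)$, which is the restriction of $Y\circ P_i$ to the words beginning with $i$. Then there is an exact sequence
\[
0\longrightarrow\Ind Y'\longrightarrow Y\circ P_i\longrightarrow \mathcal F_iY\longrightarrow0,
\]
where $\mathcal F_iY$ is the largest left closed quotient. It is finite dimensional.
\end{lem}

\begin{proof}
We first show by induction on $r$ that the dot $x_r$ is nilpotent in $T$. For $r=1$ it is zero. If the letters $r-1$ and $r$ differ, (D2) shows that a high power of $x_r$ kills their double crossing. By (D3) and induction, that double crossing is a signed power of $x_r$ plus a commuting nilpotent. If the letters are equal, use that cyclotomic (odd) nilHecke algebras on two strands are finite dimensional. Thus $T$ is finite dimensional in each type, and so is $\mathcal F_iY$.

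Exactness on the right holds by definition. Let $c$ be the central element obtained by summing $z$ over the $i$-strands. It acts nilpotently on $Y$. By Lemma~\ref{lem:ind}(1), the first two modules are free $\kk[c]$-modules of the same finite rank. The map between them has torsion cokernel, so it is injective.
\end{proof}

\begin{cor}\label{cor:tor}
\begin{enumerate}
\item For left closed modules, $\Tor^A=\Tor^T$.
\item Let $M,M'$ be right modules and $N,N'$ left modules, with the same red letters respectively. Suppose $M'$ and $N'$ are left closed. Then $(M\circ M')\lt(N\circ N')\cong(M\lt N)\otimes(M'\lt N')$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\mathcal N$ be the triangulated category generated by the modules induced from splittings whose first block is nonempty and black. It is stable under $-\circ Z$. By Frobenius reciprocity it is killed by $M\lt-$ for every left closed $M$.

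We have $Te(u\la)=Te(u)\circ\la$ and $Te(ui)=\mathcal F_iTe(u)$. So Lemma~\ref{lem:KK} shows by induction that the cone of $Ae(u)\to Te(u)$ lies in $\mathcal N$. Hence $M\lt_AT=M$, which gives (1).

For (2), restrict $N\circ N'$ to the splitting of $M\boxtimes M'$. No letter of $N'$ can enter the first block. If no letter of $N$ leaves that block, the restriction is $N\boxtimes N'$. Otherwise it lies in $\mathcal N$ as a module over the second block, and it contributes zero.
\end{proof}

\subsection{A single crossing}

The proof below adapts the comparison of induction with coinduction in \cite{LV}.

\begin{prop}\label{prop:ff}
For two red letters, $B=B_1$ preserves bounded finite-dimensional complexes and is fully faithful on them.
\end{prop}

\begin{proof}
Consider a splitting $(e,A')$ with one red letter in each of two blocks, and the reversed splitting $(\bar e,\bar A')$. By Lemmas~\ref{lem:ind} and~\ref{lem:gen}, it suffices to show that the unit $\Ind Z\to\RHom_A(B,B\Ind Z)$ is an isomorphism.

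By Lemma~\ref{lem:basis}, the basis elements of $\bar eBe$ whose shuffle part is not $\sigma_0$ span a sub-bimodule. The quotient $\Theta$ is free on $\tau_{\sigma_0}$ over $A'$, and also over $\bar A'$. Multiplication defines maps
\begin{align*}
Be\otimes_{A'}Z&\longrightarrow\Hom_{\bar A'}(\bar eA,\Theta\otimes_{A'} Z),\\
Ae\otimes_{A'}Z&\longrightarrow\Hom_{\bar A'}(\bar eB,\Theta\otimes_{A'} Z).
\end{align*}
In either line, both sides are sums over the same set of shuffles $\sigma$, through $\tau_\sigma$ on the left and $\tau_{\sigma_0\sigma^{-1}}$ on the right. The product $\tau_{\sigma_0\rho^{-1}}\tau_\sigma$ has $\ell(\sigma_0)-\ell(\rho)+\ell(\sigma)$ crossings. Its image in $\Theta$ is $\pm\tau_{\sigma_0}$ if $\rho=\sigma$, and is zero if $\rho\ne\sigma$ and $\ell(\rho)\ge\ell(\sigma)$. So both maps are isomorphisms.

Since $\bar eA$ and $\bar eB$ are projective over $\bar A'$, the first map identifies $\RHom_A(B,B\Ind Z)$ with the target of the second. The second map is then the unit.
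\end{proof}

\section{Cups and plats}\label{sec:cups}

\subsection{The cup module}

The lowest weight space of $V(\la)$ is spanned by a divided power monomial of norm $1$. By (K2), $R^\la(2\la)$ is therefore a matrix algebra, whose size does not depend on the field. Let $M_\la$ be its simple module.

No word of $M_\la$ ends in more than $\la_i$ letters $i$, because $-\la+k\alpha_i$ is not a weight for $k>\la_i$. By (K1), the $\la_i$th power of the last dot kills the words ending in $i$. Thus $M_\la$ satisfies the cyclotomic relation at both ends. By the argument which identified $T$ with $R^\la$, it extends by zero to a closed module $L_\la$ on the words $\la u\la$. Over a field, every closed module of this type is a direct sum of shifts of $L_\la$. Note that
\begin{equation}\label{eq:wt0}
\wt L_\la=0 .
\end{equation}
We write $\la M_\la$ for $M_\la$ regarded as a left closed module on the words $\la u$.

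Over $\Z$, let $L_\la$ be a graded lattice in the rational module. For dimension reasons, its reduction to every field is absolutely simple. Let $L_\la^*$ be the dual right module. The following lemma allows us to argue over fields.

\begin{lem}\label{lem:lattice}
Let $S$ be a module which is free of finite rank over $\Z$. Let $Y$ be a complex with finitely generated cohomology in each bidegree. Suppose that, for every algebraically closed field $\kk$, the module $S\otimes\kk$ is simple and $Y\lt\kk$ is a shift of it. Then $Y$ is a shift of $S$.
\end{lem}

\begin{proof}
Let $h$ be the degree of the rational cohomology. Then the cohomology modulo each prime is also concentrated in degree $h$. By universal coefficients, $Y$ has cohomology only in degree $h$, and it is torsion free. After a shift, $\Hom_A(S,H^hY)\cong\Z$. A generator is nonzero modulo every prime, so it is an isomorphism modulo every prime.
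\end{proof}

\subsection{The twist}

The following is the analogue of Webster's computation of the twist on a cup.

\begin{prop}\label{prop:twist}
There is a bidegree $t_\la$, independent of $\pi$, such that $B_1L_\la\cong L_\la\{t_\la\}$ and $L_\la^*\lt B_1\cong L^*_\la\{t_\la\}$.
\end{prop}

\begin{proof}
Work over $\kk$. The complex $Y=B_1L_\la$ is bounded and closed, so its cohomology modules are sums of shifts of $L_\la$. Suppose that its lowest and highest cohomology lie in degrees $a<b$. A nonzero homogeneous map $H^b\to H^a$ then gives a morphism
\[
Y\to H^b[-b]\to H^a[-b]\to Y[a-b]
\]
which is nonzero on cohomology. This contradicts Proposition~\ref{prop:ff}, as $L_\la$ has no negative self-extensions. So $Y$ is a shifted module. Its endomorphism algebra is $\kk$, so it is a shift of $L_\la$. Now apply Lemma~\ref{lem:lattice}.

The argument for $L_\la^*$ is the same. The two shifts agree, since both locate the top cohomology of $L_\la^*\lt B_1L_\la$. Independence of $\pi$ follows by reduction modulo $2$.
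\end{proof}

\subsection{Main results on link homology}

The \emph{plat closure} of a braid $\beta$ on $2m$ strands joins the endpoints $2i-1$ and $2i$, at the bottom and at the top. We draw $\sigma_k$ as a positive crossing of upward strands. Suppose that each component $K$ of the closure has a color $\la_K\in P^+$. Let $m_K$ be its number of cups and $w_K$ its self-writhe.

Let $X$ be the product, under $\circ$, of the modules $L_\la$ for the colors of the cups. Let $X^*$ be the product of the $L_\la^*$ for the colors of the caps. Closed modules admit no nontrivial shuffles. So $X$ is just the outer product of its factors, and over a field it satisfies the hypothesis of Lemma~\ref{lem:char}.

Put $t'_\la=(0,-(\la,\la))$. For a positive braid $\beta$, define
\begin{equation}\label{eq:def}
C_\pi(\beta)=\big(X^*\lt B_\beta X\big)\Big\{\sum_K\big(w_Kt_{\la_K}-m_K(t_{\la_K}+t'_{\la_K})\big)\Big\}.
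\end{equation}
Every link is the plat closure of a positive braid, because a full twist does not change the closure.

\begin{thm}\label{th:inv}
For every $n\geq1$ and $\pi=\pm1$, the quasi-isomorphism type of $C_\pi(\beta)$ depends only on the unoriented colored link $\mathcal K$ given by $\beta$. Moreover $C_{-1}(\beta)\lt\mathbb F_2\cong C_1(\beta)\lt\mathbb F_2$.
\end{thm}

We denote the cohomology by $H_\pi^{h,j}(\mathcal K)$, and call $H_{-1}$ \emph{odd $\osp(1|2n)$ homology}.

\begin{thm}\label{th:euler}
Suppose that $n=1$, or that each color is the spin or the vector weight. Let $\kk$ be a field. Then $H_\pi(\mathcal K;\kk)$ is finite dimensional in each internal degree, and
\[
\sum_{h,j}(-1)^hq^j\dim H^{h,j}_\pi(\mathcal K;\kk)
\]
is, up to sign, the Reshetikhin--Turaev invariant of the $0$-framed link $\mathcal K$ for $U_q(\so(2n+1))$. If all colors are spin, the total dimension is finite.
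\end{thm}

\begin{thm}\label{th:odd}
Let $n=1$, and color every component by the $2$-dimensional module. Orient $\mathcal K$, and let $\mathrm{lk}$ be the sum of its pairwise linking numbers. Then, over $\Z$,
\[
H_{-1}^{h,j}(\mathcal K)\cong Kh_{\mathrm{odd}}^{\,h+j+\mathrm{lk},\ j+3\,\mathrm{lk}}(\mathcal K).
\]
\end{thm}

These three theorems are proved in the next three sections.

\begin{rmk}
For $\pi=1$ and over a field, $A$ and $T$ are Webster's algebras $\tilde T$ and $T$, and \eqref{eq:def} is a plat version of his construction. We do not use his invariance theorem.

Three questions are left open. We do not construct maps for link cobordisms. We do not prove convergence of the Euler characteristic for the remaining colors, although Proposition~\ref{prop:R} below holds for all colors. We also do not compute examples separating $H_{-1}$ from $H_1$ when $n\ge2$.
\end{rmk}

\section{The invariance argument}\label{sec:inv}

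By Lemma~\ref{lem:lattice}, it suffices to prove the isomorphisms with simple modules in this section over an algebraically closed field. We write $L=L_\la$.

\subsection{Moving strands past a cup}

\begin{lem}\label{lem:central}
\begin{enumerate}
\item The map $\Ind Y'\to Y\circ P_i$ of Lemma~\ref{lem:KK} is an isomorphism for $Y=L$. Likewise, $P_i\circ L$ is induced from a splitting whose last block is the letter $i$.
\item Consider a splitting whose first block has the type of $L$ and whose second block is black. Let $Z$ be an $A'$-module which is closed in the first block. Then $\Ind Z$ is generated by $\tau_{\sigma_0}Z$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:wt0}, $\tau_{\sigma_0}$ has degree $0$. So Lemma~\ref{lem:KK} gives $\ch(P_i\circ L)\le\ch(L\circ P_i)$ coefficientwise. Since $L$ is closed at both ends, the reflected lemma gives the opposite inequality. Both injections are therefore isomorphisms.

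In (2) we may assume that $Z=L\boxtimes(P_{i_1}\circ\dots\circ P_{i_d})$. Apply (1) to move the black letters past $L$ one at a time. After each step the block of $L$ is again closed, so it is again a sum of shifts of $L$.
\end{proof}

\begin{prop}\label{prop:slide}
For all colors $\la,\mu$ there are isomorphisms, with no shift,
\begin{enumerate}
\item $B_1B_2(L_\la\circ\mu)\cong\mu\circ L_\la$ and $B_2B_1(\mu\circ L_\la)\cong L_\la\circ\mu$;
\item $B_2B_1B_3B_2(L_\la\circ L_\mu)\cong L_\mu\circ L_\la$;
\item $B_2B_1B_1B_2(L_\la\circ L_\mu)\cong L_\la\circ L_\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1) and (2) the functor is $B_w$, where $w$ exchanges the red letters of the two factors. Both factors are closed, so $\sigma_0$ is the only shuffle inducing $w$. It has degree $0$ by \eqref{eq:wt0}. Now apply Lemmas~\ref{lem:ind}(1) and~\ref{lem:char}.

In (3) the left side is closed. Deleting the final red letter therefore loses no words, and it commutes with $B_1$ and $B_2$. So, with $Y=\mu M_\mu$, it suffices to show that $B_2B_1B_1B_2(L\circ Y)$ is a module with the character of $L\boxtimes Y$.

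By Lemma~\ref{lem:ind}(1), $N=B_1B_2(L\circ Y)$ is a module. Its words consist of $\mu$ followed by a shuffle of words of $L$ and $M_\mu$. As a module on the letters after $\mu$, it is induced as in Lemma~\ref{lem:central}(2). Hence it is generated by $Z=\tau_{\sigma_0}(L\boxtimes Y)$. This subspace is the whole restriction of $N$ to the splitting of $Y\boxtimes L$, because the words of $L$ begin with a red letter. We obtain a surjection $\Ind Z\to N$. Both sides are sums over the same shuffled words, so it is an isomorphism.

Finally, $B_2B_1\Ind Z$ involves a single shuffle, since $Y$ begins and $L$ ends with a red letter. Both exchanges of blocks have degree $0$, so the character is as required.
\end{proof}

\subsection{Stabilization}

\begin{lem}\label{lem:zigzag}
We have $L^*\lt(\la\circ\la M_\la)\cong\kk\{t_\la+t'_\la\}$.
\end{lem}

\begin{proof}
The module $B_1(\la M_\la\circ\la)$ involves a single shuffle. Its degree is $(\la,\la)$, since $\wt(\la M_\la)=-\la$. By Lemma~\ref{lem:char} we get $\la\circ\la M_\la\cong B_1(\la M_\la\circ\la)\{t'_\la\}$. By Proposition~\ref{prop:twist} and Frobenius reciprocity, the complex in question is
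\[
\big((\la M_\la)^*\lt\la M_\la\big)\{t_\la+t'_\la\}.
\]
By Corollary~\ref{cor:tor}(1), this can be computed over the matrix algebra $R^\la(2\la)$.
\end{proof}

\begin{prop}\label{prop:stab}
Let $\beta$ be a positive braid on $2m$ strands, and let $\la$ be the color of the last cup. Then
\[
(X^*\circ L^*)\lt B_{\beta\sigma_{2m}}(X\circ L)\cong(X^*\lt B_\beta X)\{t'_\la\}.
\]
\end{prop}

\begin{proof}
Let $W=B_{2m}(X\circ L)$. Restrict it to the splitting of $X\boxtimes L$, and put $Z=L^*\lt_{A_2}eW$. By Lemma~\ref{lem:ind}(2), the left side is $X^*\lt B_\beta Z$. So we must show that $Z\cong X\{t'_\la\}$. By Lemma~\ref{lem:char} it suffices to compute, for each word $u$, the complex
\[
e(u)Z=(e(u)A\circ L^*)\lt W.
\]

Suppose that $u$ ends in a black letter $i$. By Lemma~\ref{lem:central}(1), the first factor is induced from a splitting whose last block is $i$. Since $W$ is closed, $e(u)Z=0$.

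Suppose that $u=u'\la$. By Proposition~\ref{prop:twist} we have $W\cong B_{2m}B_{2m+1}(X\circ L)\{-t_\la\}$. Proposition~\ref{prop:slide}(1) for right modules gives
\[
(e(u')A\circ\la\circ L^*)\lt B_{2m}\lt B_{2m+1}\cong e(u')A\circ L^*\circ\la .
\]
Restrict $X\circ L$ to the words which begin with $u'$ and end with $\la$. As a module on the letters in between, this restriction is $e(u)X\otimes(\la\circ\la M_\la)$. Lemma~\ref{lem:zigzag} now gives $e(u)Z\cong e(u)X\{t'_\la\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:inv}}

We use Birman's theorem \cite{Bi}, in its form for links with labelled components, together with Hilden's generators \cite{Hi}. Two colored plats give isotopic colored links if and only if they are related by the following moves and their inverses:
\begin{enumerate}
\item[(H)] multiplication on either side by $\sigma_{2i-1}$, by $\sigma_2\sigma_1^2\sigma_2$, or by $\sigma_{2i}\sigma_{2i-1}\sigma_{2i+1}\sigma_{2i}$;
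\item[(S)] replacing $\beta$ on $2m$ strands by $\beta\sigma_{2m}$ on $2m+2$ strands.
\end{enumerate}

First let $\beta$ be positive. The move $\sigma_{2i-1}$ shifts $X^*\lt B_\beta X$ by $t_\la$ and lowers one $w_K$ by $1$. The other moves (H) change neither, by Proposition~\ref{prop:slide}. The move (S) shifts the complex by $t'_\la$ and raises both $w_K$ and $m_K$ by $1$. In every case \eqref{eq:def} is unchanged.

The full twist $\Delta^2$ on $2m$ strands is central, and it is a product of the positive braids listed in (H). For arbitrary $\beta$ we may therefore define $C_\pi(\beta)=C_\pi(\Delta^{2N}\beta)$ with $N$ large. This is invariant under (H).

For (S), the braid $\Delta^2$ is still such a product on $2m+2$ strands. Hence
\[
C_\pi(\beta\sigma_{2m})\cong C_\pi(\Delta^{2N}\beta\sigma_{2m})\cong C_\pi(\Delta^{2N}\beta)=C_\pi(\beta).
\]
Finally, all ingredients of \eqref{eq:def} are independent of $\pi$ modulo $2$. \qed

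\section{Decategorification}\label{sec:decat}

In this section we work over an algebraically closed field, and use the coproduct
\[
E_i\mapsto E_i\otimes K_i+1\otimes E_i,\qquad F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i,\qquad K_i=q^{(\alpha_i,\wt)}.
\]

\subsection{The braiding}

Consider finite-dimensional left closed modules with a given sequence of red letters. By Lemma~\ref{lem:gen} and (K2), the product $\circ$ identifies their Grothendieck group over $\Q(q^{1/2})$ with the tensor product of the corresponding modules $V(\la)$. By Lemma~\ref{lem:ind}(1), deleting a last letter $i$ is the action of $E_i$.

\begin{prop}\label{prop:R}
The functor $B_k$ induces the braiding $\check R$ of the factors $k$ and $k+1$. The class of $L_\la$ spans the invariants of $V(\la)\otimes V(\la)$.
\end{prop}

\begin{proof}
The class of $L_\la$ is nonzero, has weight $0$, and is killed by every $E_i$. This proves the second claim.

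For the first we may assume that there are two red letters $\la,\mu$. The braiding has the form $\check R=\mathrm{flip}\circ q^{-(\wt,\wt)}\circ(1+\Theta')$, where $\Theta'$ strictly lowers the weight of the first factor. Both $\check R$ and $B_1$ commute with the $E_i$.

Let $p$ project $V(\mu)\otimes V(\la)$ onto $V(\mu)\otimes v^+_\la$, where $v^+_\la$ is the highest weight vector. Thus $p$ keeps the words which end in a red letter. A vector killed by $pE_{i_1}\cdots E_{i_d}$ for all sequences is zero, as one sees from its terms of maximal weight in the second factor. So it suffices to show that $pB_1=p\check R$.

Both maps kill $a\otimes b$ if $\wt a\ne\la$. Both send $v_\la^+\otimes b$ to $q^{-(\la,\wt b)}\,b\otimes v^+_\la$. For $B_1$ this is Lemma~\ref{lem:ind}(1).
\end{proof}

\subsection{Proof of Theorem~\ref{th:euler}}

For the colors in question, each weight space of $V(\la)$ is spanned by one divided power monomial, whose norm lies in $1+q\mathbb N[q]$. So each nonzero $R^\la(\nu)$ is graded Morita equivalent to a nonnegatively graded algebra with degree zero part $\kk$. For the spin weight this algebra is $\kk$, since all weights are extremal.

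By Lemma~\ref{lem:gen} and Corollary~\ref{cor:tor}, the $\Tor$ groups between bounded finite-dimensional left closed complexes are therefore finite in each internal degree, with degrees bounded below. For spin colors they are finite dimensional. In particular the Euler characteristic of $X^*\lt-$ is a linear functional on the tensor product. By Corollary~\ref{cor:tor}(2) it is the product of the functionals $\chi_\la$ given by the $L^*_\la$.

Each $\chi_\la$ is nonzero by Lemma~\ref{lem:zigzag}. It kills every $[\mathcal F_iY]$, by Lemma~\ref{lem:KK} and the closedness of $L^*_\la$. That lemma also gives
\[
\ch\mathcal F_iY=\ch(Y\circ P_i)-q^{(\alpha_i,\wt Y)}\ch(P_i\circ Y).
\]
Hence $\mathcal F_i$ acts on a product as $\mathcal F_i\otimes K_i+1\otimes\mathcal F_i$. On one factor it is cyclotomic induction, which acts as $q^{-(\alpha_i,\alpha_i)/2}F_iK_i$. So it acts by this element on every tensor product. Thus $\chi_\la$ is a nonzero invariant functional.

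By Proposition~\ref{prop:R}, the Euler characteristic of \eqref{eq:def} is now the Reshetikhin--Turaev invariant multiplied by $\pm\prod_Ka_{\la_K}^{m_K}b_{\la_K}^{w_K}$, for certain nonzero constants $a_\la,b_\la$. Apply Theorem~\ref{th:inv} to the plats $1$, $\sigma_1$ and $\sigma_2$ of the unknot. This gives $a_\la=\pm1$ and $b_\la=\pm1$. \qed

\section{Odd rank one}\label{sec:rank1}

In this section $n=1$ and $\pi=-1$, and we work over $\Z$. All red letters are the fundamental weight, written $|$, and the black letter is written $\bl$. Thus $L=\Z$ on the word $|\bl|$, and $t'=(0,-\frac12)$.

\subsection{Resolving a crossing}

A red crossing acts as the identity operator. Hence $B_k=J_k\{0,-\frac12\}$, where $J_k=Ae_kA$ and $e_k$ is the idempotent of the words whose red letters $k$ and $k+1$ are adjacent. Put $U_k=A/J_k$, and let $f:A\to U_k$ be the projection. Then $J_k$ is quasi-isomorphic to the complex $A\to U_k$ in degrees $0,1$.

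For two red letters and one black letter, $U_1=L\otimes L^*$, and $L$ has the resolution
\begin{equation}\label{eq:res}
0\to Ae(|\bl|)\{0,2\}\to\big(Ae(\bl||)\oplus Ae(||\bl)\big)\{0,1\}\to Ae(|\bl|)\to L\to0 .
\end{equation}
To check exactness, record a submodule of $Ae(|\bl|)$ by three ideals of $\Z[x]$, at the words $\bl||$, $|\bl|$ and $||\bl$. The whole module is $(1,1,x)$. The two middle terms embed as $(1,x,x^2)$ and $(x,x,x)$. Their sum is $(1,x,x)$ and their intersection is $x\cdot(1,1,x)$.

Consequently $L^*\lt L$ has cohomology $\Z$ in the bidegrees $(0,0)$ and $(-2,2)$. It follows that $t=(-1,\frac32)$.

\subsection{An odd deformation}

Let $\theta$ be odd of degree $2$, with $\theta^2=0$. For an integer vector $c$, replace the factor $x$ at the $a$th red strand by $x-c_a\theta$. This defines an algebra $A_c$ over $\Z[\theta]$. For integers $a,b$ one checks that
\begin{gather*}
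(x-b\theta)(x-a\theta)=x^2+(a-b)\theta x,\qquad x(x-a\theta)=(x-a\theta)(x-2a\theta),\\
\partial(x_1-a\theta)+(x_2-a\theta)\partial=1,
\end{gather*}
and that $\partial$ anticommutes with $(x_1-a\theta)(x_2-a\theta)$. So the straightening in Lemma~\ref{lem:basis} still works, and $A_c$ is free over $\Z[\theta]$ on the same basis.

Now let a red crossing have parameters $c$ below and $c'$ above. Relation (D4) for $|\bl|$ requires $c_k'=c_{k+1}$. For $\bl||$ it requires $c'_k-c'_{k+1}=c_k-c_{k+1}$. Thus $B_k$ deforms to an $(A_{c'},A_c)$-bimodule, free over $\Z[\theta]$, when
\begin{equation}\label{eq:burau}
(c'_k,c'_{k+1})=(c_{k+1},\,2c_{k+1}-c_k),\qquad c'_a=c_a\ \text{ otherwise}.
\end{equation}

We recall the cohomological operators of a first order deformation (cf.\ \cite{Ei}). Lift the differential of a complex $Y$ of projective $A$-modules to $A_c$. Its square is $\theta\,\eta(c)$, where $\eta(c)$ is an odd endomorphism of $Y$ of bidegree $(2,-2)$. This is the action of the Hochschild class of $A_c$. It is linear in $c$, compatible with induction, and supercommutes with all morphisms in the derived category. It vanishes if $Y$ deforms.

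On a derived tensor product, the actions through the two factors agree. For a complex of bimodules, the operator of $(A_{c'},A_c)$ is the difference of $\eta(c')$ acting at the top and $\eta(c)$ acting at the bottom. In particular $B_k$ intertwines $\eta(c)$ and $\eta(c')$ under \eqref{eq:burau}. This is the Fox coloring rule, known for dots in odd Khovanov homology (cf.\ \cite{Ma}).

Let $\epsilon_a$ be the standard basis vectors, and put $\xi_a=(-1)^a\eta(\epsilon_a)$. For $a\ne k,k+1$, the inclusion $J_k\subset A$ deforms in the direction $\epsilon_a$. So $\xi_a$ commutes with $U_k$.

In \eqref{eq:res}, the lifted differential has square $\pm\big((x-c_1\theta)-(x-c_2\theta)\big)$. Hence $\xi_1=\xi_2$ on $L$. Moreover $\xi_1$ maps a generator of $L^*\lt L$ in bidegree $(-2,2)$ to a generator in bidegree $(0,0)$.

\subsection{The vertices of the cube}

By the moves (H), the complex $B_\gamma X$ depends, up to shift, only on the tangle obtained by putting the positive braid $\gamma$ on the cups. So every crossingless matching $a$ has a complex $X_a$. We suppress shifts in this subsection.

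\begin{lem}\label{lem:TL}
\begin{enumerate}
\item If $a$ joins $k$ and $k+1$, then $\xi_k=\xi_{k+1}$ on $X_a$. There is a morphism $g$ such that $(g,U_k(\xi_k)g):X_a\oplus X_a\to U_kX_a$ is an isomorphism.
\item Otherwise $U_kX_a\cong X_{a'}$, where $a'$ is obtained from $a$ by adding a cap and a cup at $k,k+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $l=1$ in case (1) and $l=2$ in case (2). Draw the arcs of $a$ in the disc containing their endpoints. There is a diffeomorphism of the disc which takes the standard arcs to those of $a$, and the segment $[l,l+1]$ to $[k,k+1]$. After multiplication by full twists, its braid is $\gamma\sigma_l^p$. Here $p\ge0$, and $\gamma$ is obtained from a positive braid by doubling one strand.

Thus $\gamma$ is a product of permutation braids $w$, each with $ws_b=s_{b'}w>w$, where $b,b'$ are the positions of the doubled strand. By Lemma~\ref{lem:ind}(3),
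\[
B_w\lt U_b\cong B_w/B_{ws_b}\cong U_{b'}\lt B_w .
\]
Hence $U_kX_a\cong B_\gamma U_lB_l^pX$.

(1) Here $X_a\cong B_\gamma X$. By \eqref{eq:burau}, the crossings of the doubled strand act on parameters by
\[
(b,b',d)\mapsto(d,2d-b,2d-b'),\qquad (d,b,b')\mapsto(b,b',d+2b'-2b).
\]
So $\gamma$ sends $\epsilon_1+\epsilon_2$ to $\pm(\epsilon_k+\epsilon_{k+1})$, which proves $\xi_k=\xi_{k+1}$. Also, the preimage $c$ of $\epsilon_k$ satisfies $c_1-c_2=\pm1$.

Now $U_1X=X\otimes(L^*\lt L)\cong X\oplus X$. On it, $U_1(\eta(c))$ is the sum of $\pm\xi_1$ on $L^*\lt L$ and an operator on $X$. So we may take for $g$ the map induced by the generator in bidegree $(-2,2)$.

(2) It suffices to treat $X=L\circ L$, and to show that $Y=U_2B_2^pX$ is isomorphic to $N=B_1B_2X$, the complex of the nested matching. Work over an algebraically closed field. The invariants in the fourth tensor power have dimension $2$. So there are at most two simple closed modules of this type, and $X$ is one of them.

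Both $Y$ and $N$ are closed and killed by $e_2$, whereas $e_2X\ne0$. For $N$ this follows from Lemma~\ref{lem:ind}(1), which also shows that $N$ is a module. Hence all composition factors of $Y$ and $N$ are shifts of the other simple module.

Let $u=|\bl|\bl||$. Counting shuffles gives $\dim e(u)N=1$. We have $e(u)U_2=e(|\bl)A\circ L^*\circ e(|)A$, and this absorbs $B_2^p$ by Proposition~\ref{prop:twist}. So $e(u)Y$ has one-dimensional cohomology by Lemma~\ref{lem:zigzag}. Thus $Y$ and $N$ are both simple, and Lemma~\ref{lem:lattice} finishes the proof.
\end{proof}

Fix a positive braid word. For a subset $s$ of its crossings, replace $B_k$ by $U_k$ at the crossings in $s$, and by $A$ at the others. Let $V(s)$ be the cohomology obtained by placing the result between $X^*$ and $X$. Let $D(s)$ be the corresponding planar diagram, with $U_k$ drawn as a cap and a cup. Each point $p$ of the braid at a level between crossings gives an operator $\xi_p$ on $V(s)$, and these operators anticommute.

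\begin{prop}\label{prop:vertex}
The operator $\xi_p$ depends only on the circle of $D(s)$ through $p$. The group $V(s)$ is free of rank one over the exterior algebra $\Lambda(s)$ on the circles of $D(s)$.
\end{prop}

\begin{proof}
Cut $D(s)$ at some level. Below it lie a matching $a$ and some closed circles. Let $Z$ be the complex of this lower part. Apply Lemma~\ref{lem:TL} at each crossing in $s$ in turn. We obtain a point on each closed circle and a morphism $g:X_a\to Z$, such that the maps $\prod_{p\in S}\xi_p\cdot g$ give an isomorphism $\bigoplus_SX_a\cong Z$. Here $S$ runs over the subsets of the chosen points.

In particular the operators at the two ends of a cup agree. By symmetry, so do those at the two ends of a cap. They also agree along vertical segments. This proves the first claim.

For the second, let $u$ be the unique word of $X$. Then $X^*=e(u)U_1\lt U_3\lt\cdots\lt U_{2m-1}$. So we may continue the induction through these factors and then apply $e(u)$. This shows that $V(s)$ has a $\Z$-basis $\prod_{p\in S}\xi_p\cdot1_s$, with one point $p$ for each circle. As $V(s)$ is torsion free, $\xi_p^2=0$.
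\end{proof}

\subsection{The edges of the cube}

For a crossing $y=\sigma_k$ of the word, put
\[
\phi_y=\xi_{k+1}^{\,\mathrm{above}}-\xi_k^{\,\mathrm{below}}.
\]
In either smoothing, these two points lie on the two different arcs near $y$.

\begin{lem}\label{lem:zeta}
There is an odd morphism of bimodule complexes $\zeta:U_k\to A$, of bidegree $(2,-2)$, with $\zeta f=\phi_y$ and $f\zeta=\phi_y$.
\end{lem}

\begin{proof}
Take $c=(-1)^k\epsilon_k$ and $c'=-(-1)^k\epsilon_{k+1}$. They satisfy \eqref{eq:burau}, and the operator of $(A_{c'},A_c)$ is $\phi_y$. Represent $U_k$ as the cone of a map $\mathcal J\to\mathcal A$ between projective bimodule resolutions of $J_k$ and $A$.

Since $J_k$ deforms, we can lift the differential of $\mathcal J$ so that it still has square zero. Lift the map and the differential of $\mathcal A$ arbitrarily. The resulting chain map $\phi_y$ on the cone has image in the subcomplex $\mathcal A$, and it restricts to $\phi_y$ on $\mathcal A$. Let $\zeta$ be this map with target $\mathcal A$.
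\end{proof}

Choose homogeneous generators $1_s\in V(s)$. Consider an edge $e:s\to s'=s\cup\{y\}$. The map $f:V(s)\to V(s')$ commutes with all $\xi_p$, and $\zeta$ anticommutes with them.

\begin{lem}\label{lem:edge}
There is a sign $u_e$ such that
\begin{align*}
f(1_s)&=u_e\,1_{s'}, & \zeta(1_{s'})&=u_e\,\phi_y1_s &&\text{if $e$ merges two circles},\\
f(1_s)&=u_e\,\phi_y1_{s'}, & \zeta(1_{s'})&=u_e\,1_s &&\text{if $e$ splits a circle}.
\end{align*}
\end{lem}

\begin{proof}
For a merge, $\phi_y$ is zero in $\Lambda(s')$, and it is a difference of two distinct generators in $\Lambda(s)$. So $\zeta(1_{s'})$ is killed by $\phi_y$, and therefore lies in $\phi_y\Lambda(s)1_s$. The identity $\zeta f(1_s)=\phi_y1_s$ and homogeneity now force the first line. For a split, exchange the roles of $f$ and $\zeta$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:odd}}

We recall the complex of \cite{ORS}. Each crossing carries an arrow joining the two arcs of its $0$-smoothing, and a quarter turn gives an arrow for the $1$-smoothing. The vertex groups are the $\Lambda(s)$. A merge acts by the natural projection. A split acts by multiplication with the difference of the two new circles, ordered by the arrow.

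The edge maps are then multiplied by signs. On a face with nonzero composites, the signs must make the face anticommute. The composites vanish precisely when two linked arrows are attached to one circle. Such faces form two classes, $\mathsf X$ and $\mathsf Y$, which are exchanged by reversing one arrow. The product of the four signs must be $1$ on one class and $-1$ on the other. Every such choice of signs computes $Kh_{\mathrm{odd}}$.

In our cube the $0$-smoothing of $\sigma_k$ is the vertical one. Let the arrow at $y$ run from the arc containing the first point of $\phi_y$ to the arc containing the second. Identify $V(s)$ with $\Lambda(s)$ by reversing products. By Lemma~\ref{lem:edge}, each edge map is then $u_e$ times that of \cite{ORS}. Our cube commutes, so after inserting the standard cube signs every face anticommutes.

It remains to treat a face $s,s_1,s_2,s_{12}$ given by linked arrows at $y_1$ and $y_2$. The two edges leaving $s$ are splits, and the other two are merges. The map $f$ at $y_1$ commutes with the map $\zeta$ at $y_2$. Evaluate both composites on $1_{s_2}$. Lemma~\ref{lem:edge} gives
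\[
u_{s_2\to s_{12}}\,u_{s_1\to s_{12}}\,\phi_{y_2}=u_{s\to s_2}\,u_{s\to s_1}\,\phi_{y_1}\qquad\text{in }\Lambda(s_1).
\]
In $D(s_1)$ both arrows join the same two circles, so $\phi_{y_2}=\pm\phi_{y_1}\ne0$. The product of the four signs is therefore $1$ if the arrows point to the same circle, and $-1$ otherwise. This alternative depends only on the configuration of arrows, and it changes when one arrow is reversed. So it is the division into $\mathsf X$ and $\mathsf Y$. The standard cube signs multiply each product by $-1$. Hence the cube of the groups $V(s)$ is the odd Khovanov complex.

Now filter $X^*\lt B_\beta X$ by $|s|$. The $E_1$ page is this cube. Each $V(s)$ lies on a line $h+j=\mathrm{const}$, because $\xi_p$ has bidegree $(2,-2)$. The constant does not depend on $s$, because the edge maps are nonzero of bidegree $(0,0)$. In each internal degree the spectral sequence thus has a single row. So $H_{-1}(\mathcal K)$ is the cohomology of the odd Khovanov complex.

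Finally we compare gradings. In the total complex, $h+j-|s|$ is constant. The degree $j$ and the quantum degree of \cite{ORS} are both preserved by the edges and lowered by $2$ by each $\xi_p$. So it suffices to compare the gradings on $1_\emptyset$.

Let $n_\pm$ be the numbers of positive and negative crossings, and put $w=\sum_Kw_K=n_+-n_--2\,\mathrm{lk}$. By \eqref{eq:def}, with $t=(-1,\frac32)$ and $t'=(0,-\frac12)$, the element $1_\emptyset$ has
\[
h=-m-w,\qquad j=m-\tfrac12(n_++n_-)+\tfrac32w .
\]
In \cite{ORS} it has homological degree $-n_-=h+j+\mathrm{lk}$, and quantum degree $m+n_+-2n_-=j+3\,\mathrm{lk}$. \qed

\end{document}
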